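\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\newcommand\A{\mathcal{A}}
\newcommand\B{\mathcal{B}}
\newcommand\W{\mathcal{W}}
\newcommand\M{\mathfrak{M}}
\newcommand\Sg{\mathfrak{S}}
\newcommand\ve{\mathbf}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}
\title[Progressions in sparse sets of primes $a^2+b^2$]{Arithmetic progressions in the primes $a^2+b^2$\\ with $b$ in an arbitrary sparse set}
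\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k\geq3$ we find $\delta>0$ with the following property. If $\B$ is any set of positive integers with $|\B\cap[1,Y]|\geq Y^{1-\delta}$ for all large $Y$, then the primes $a^2+b^2$ with $b\in\B$ contain infinitely many non-trivial $k$-term arithmetic progressions. Nothing is assumed about $\B$ except its size. In particular we obtain such progressions among the prime values of thin polynomials of Friedlander--Iwaniec type. The main step is a power-saving equidistribution theorem for multiple correlation sequences along shifted squares. Its proof uses rational rotations of the plane, and needs neither nilsequences nor the inverse theorem for the Gowers norms.
\end{abstract}

\maketitle

\section{Introduction}

Green and Tao \cite{GT} proved that every set of primes of positive relative density contains arithmetic progressions of all lengths. Their method extends to various sets that are smaller than the primes by a power of the logarithm, such as the primes $x^2+y^2+1$ \cite{SunPan}. By the recent quasipolynomial bounds in Szemer\'edi's theorem \cite{OAI}, the size of such a set is already enough. For a set with only $X^{1-\delta}$ elements up to $X$, Behrend's construction shows that size alone can never be enough.

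Long progressions are known in few sets of primes that are this sparse. Li and Pan \cite{LiPan} found $k$-term progressions in the Piatetski-Shapiro primes $\lfloor n^c\rfloor$ for $c$ close to $1$ in terms of $k$. Shao and Sun \cite{ShaoSun}, whose paper is our starting point, widened the range of $c$ and counted solutions to all linear systems of finite complexity. Primes with digital restrictions are treated in \cite{Menon,Digits}. In all these examples the condition defining the set has an explicit Fourier expansion.

A second classical family of sparse primes consists of the primes $a^2+b^2$ with $b$ restricted to a set $\B$. Fouvry and Iwaniec \cite{FoI} counted them when $\B$ has density $(\log Y)^{-O(1)}$ in $[1,Y]$, and Friedlander and Iwaniec \cite{FI} when $\B$ is the set of squares; see also \cite{HBL,Pratt}. Merikoski \cite{Mer} showed that there are infinitely many for \emph{every} $\B$ with $|\B\cap[1,Y]|\gg Y^{1-\delta}$, where $\delta>0$ is a small constant. Much less is known about their additive structure. Grimmelt \cite{Gri} proved Vinogradov's theorem for them when $\B$ is the set of primes. Finding even three-term progressions of primes $a^2+b^4$ is posed as an open problem in \cite[Problem 3.4]{Conlon}.

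We prove the Green--Tao theorem in Merikoski's generality.

\begin{theorem}[Progressions of primes $a^2+b^2$]\label{thm:GT}
For every $k\geq3$ there is $\delta>0$ such that the following holds. If $\B$ is a set of positive integers with $|\B\cap[1,Y]|\geq Y^{1-\delta}$ for all large $Y$, then the primes of the form $a^2+b^2$ with $a\in\Z$ and $b\in\B$ contain infinitely many non-trivial $k$-term arithmetic progressions.
\end{theorem}

This follows from a relative density statement. Let $\chi$ be the non-principal character modulo $4$ and put
\[
\Sg(b)=\prod_{p\mid b}\Big(1-\frac{\chi(p)}{p-1}\Big)^{-1}.
\]
For $1\leq b\leq Y$, the expected number of $a\leq Y$ with $a^2+b^2$ prime has order $\Sg(b)Y/\log Y$.

\begin{theorem}[Szemer\'edi's theorem for these primes]\label{thm:Sz}
For every $k\geq3$ there is $\delta>0$ such that the following holds. Let $c_0>0$, let $Y$ be large in terms of $k$ and $c_0$, and let $\B\subset[1,Y]\cap\Z$ satisfy $|\B|\geq Y^{1-\delta}$. Every set $\A$ of primes with
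\[
\#\{(a,b):1\leq a\leq Y,\ b\in\B,\ a^2+b^2\in\A\}\geq \frac{c_0Y}{\log Y}\sum_{b\in\B}\Sg(b)
\]
contains a non-trivial $k$-term arithmetic progression.
\end{theorem}

\begin{corollary*}
Let $k\geq3$ and let the integer $r$ be large in terms of $k$. Each of the following sets contains infinitely many non-trivial $k$-term arithmetic progressions:
\begin{enumerate}
\item the primes of the form $a^2+(x_1^2+x_2^4+\cdots+x_r^{2^r})^2$;
\item the primes $p=a^2+b^2$ with $0<b\leq p^{1/2-1/r}$;
\item the primes $a^2+b^2$ in which $b$ avoids a given digit in base $r$;
\item the primes $a^2+b^2$ in which $b$ has no prime factor above $(\log b)^r$.
\end{enumerate}
\end{corollary*}

The polynomial in (1) takes only $O(X^{1-2^{-r-1}})$ values up to $X$, and for $r=1$ it is $a^2+x^4$. As far as we know, all these statements are new for $k\geq4$.

\begin{remark*}
Our $\delta$ is very small. We do not reach the primes $a^2+b^4$, and we do not obtain an asymptotic count of prime progressions. Some dependence of $\delta$ on $k$ is necessary in Theorem \ref{thm:Sz}. Indeed, put each $b\leq Y$ into $\B$ independently with probability $2Y^{-\delta}$. There are $O(Y^{4+\eps})$ non-trivial progressions $(a_j^2+b_j^2)_{j\leq k}$ with $a_j,b_j\leq Y$. The squares contain no four-term progression, so by Szemer\'edi's theorem more than $5/\delta$ of the $b_j$ are distinct once $k$ is large. With high probability no progression then has all its $b_j$ in $\B$.
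\end{remark*}

The difficulty lies in constructing a pseudorandom majorant. Matthiesen \cite{Mat} evaluated linear correlations of the number $r(n)$ of representations as a sum of two squares, with relative error $o(1)$. We need to save a power, and to do so with an arbitrary weight on $b$. Let $\mathcal F_Q$ be the set of rationals modulo $1$ with denominator at most $Q$. For $\lambda:[1,Y]\cap\Z\to\C$ put
\[
r_\lambda(n)=\frac1Y\sum_{\substack{a^2+b^2=n\\ a>0}}2a\,\lambda(b),\qquad
r_{\lambda,Q}(n)=\frac1Y\sum_b\lambda(b)\sum_{\gamma\in\mathcal F_Q}\E_a\,e\big(\gamma(a^2+b^2-n)\big),
\]
where $\E_a$ is the mean over a period.

\begin{theorem}[Gowers uniformity with arbitrary coefficients]\label{thm:U}
Let $s\geq2$ and $Q=Y^\tau$, where $\tau>0$ is fixed and small in terms of $s$. Uniformly for $|\lambda|\leq1$,
\[
\|r_\lambda-r_{\lambda,Q}\|_{U^s(2Y^2,4Y^2]}\ll_{s,\tau}Q^{-2^{-s-2}}.
\]
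\end{theorem}

Here is the idea of the proof. Let $D$ be a dual function for a Gowers norm, and put $F(z)=D(|z|^2)$ for $z\in\Z[i]$. We must evaluate the sum of $F$ along almost every horizontal line. For any Gaussian integer $w$ we have $F(w\zeta)=F(\bar w\zeta)$. So $F$ has a rotational symmetry, but only on the sparse sublattice $w\Z[i]$. Our key estimate, Proposition \ref{prop:ideal}, says that the autocorrelations of $F$ hardly change on passing to this sublattice, for most $w$, even when the shift depends on $w$. Structure along horizontal lines therefore reappears in polynomially many directions, and Parseval's identity confines it to the major arcs. There a second use of rotations reduces matters to $r=4(1*\chi)$. We treat this function by moving a small factor from one divisor to the other.

Several ingredients are borrowed. Lemma \ref{lem:PET} is Bergelson's PET induction \cite{Berg}. The comparison of box norms in Section \ref{sec:ideal} is a lossless relative of the concatenation theorems in \cite{TZ,PP,KKL}, and we replace functions by dual functions as in \cite{PP}. Averaging over small factors is the Tur\'an--Kubilius method, as used by K\'atai \cite{Katai}. It was combined with Gowers norms over $\Z[i]$ by Frantzikinakis and Host \cite{FH}; see also Green and Sawhney \cite{GS}. Lemma \ref{lem:periodic} is a variant of the fundamental lemma of Montgomery and Vaughan \cite{MV}.

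Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:ideal} proves the sublattice estimate, and Section \ref{sec:squares} applies it to shifted squares. The majorant is built in Section \ref{sec:majorant}, and the theorems are deduced in Section \ref{sec:deduction}.

\section{Preliminaries}\label{sec:prelim}

We write $e(x)=e^{2\pi ix}$, $[N]=\{1,\dots,N\}$, and $n\sim N$ for $N<n\leq2N$. For a periodic function, $\E$ and $\|\cdot\|_2$ refer to the mean over a period. The parameter $Y$ is large. A \emph{small power of $Y$} is $Y^\tau$, where $\tau>0$ is fixed and sufficiently small in terms of the complexity parameters: $k$, $s$, and the numbers of functions and variables involved. Exponents called $c$ or $C$ are positive, may change from line to line, and depend only on the complexity parameters. Implied constants may depend on all fixed quantities, including $\tau$. Thus a saving of $(Y^\tau)^{-c}$ absorbs any factor $Y^\eps$.

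\subsection{Gowers norms and correlation sequences}

Let $d\in\{1,2\}$, and identify $\Z^2$ with $\Z[i]$. For $g:\Z^d\to\C$ supported on $|z|\ll A$, the dual function and the Gowers norm at scale $A$ are
\[
\mathcal D_sg(z)=A^{-ds}\sum_{\ve h\in(\Z^d)^s}\ \prod_{\omega\in\{0,1\}^s\setminus\{0\}}\mathcal C^{|\omega|}g(z+\omega\cdot\ve h),\qquad
\|g\|_{U^s}^{2^s}=A^{-d}\sum_zg(z)\mathcal D_sg(z),
\]
where $\mathcal C$ is complex conjugation. For $s\geq3$ the norm is unchanged when $g$ is multiplied by a quadratic phase. The norm in Theorem \ref{thm:U} is that of the restriction to the interval, at scale $Y^2$.

\begin{definition}
A \emph{correlation sequence of length $m$} is a function on $\Z$ of the form
\[
D(n)=\E_{x\in G}\prod_{j=1}^mf_j(x+ng_j),
\]
where $G$ is a finite abelian group, $g_j\in G$ and $|f_j|\leq1$.
\end{definition}

Lengths add under multiplication, and $D(qn+r)$ has the same length as $D$. Rational linear phases and indicators of residue classes have length $2$. The main example is as follows. Let $N$ be prime, let $\psi_1,\dots,\psi_t$ be nonzero, pairwise independent linear forms on $\mathbb F_N^d$, and let $|f_i|\leq1$ for $i\neq j$. Then
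\begin{equation}\label{eq:dual}
\E_{\ve x}\prod_{i=1}^tf_i(\psi_i(\ve x))=\E_{n\in[N]}f_j(n)D(n),
\end{equation}
where $D$ has length at most $t$ and $G=\ker\psi_j$. This is because each $\psi_i$ with $i\neq j$ maps $G$ onto $\mathbb F_N$.

\begin{lemma}[PET induction]\label{lem:PET}
Let $G$ be a finite abelian group, let $P_1,\dots,P_m$ be polynomials of degree at most $2$ on $\Z^d$ with coefficients in $G$, and let $|f_j|\leq1$. Let $u:\Z^d\times G\to\C$ be bounded by $1$ and vanish unless $|w|\ll A$. Put
\[
[u]_s=A^{-ds}\sum_{\ve h\in(\Z^d)^s}\sup\Big|A^{-d}\sum_w\E_x\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}u\big(w+\omega\cdot\ve h,\,x+R_\omega(w)\big)\Big|,
\]
the supremum being over all maps $R_\omega:\Z^d\to G$. For every $s\geq s_0(m)$,
\[
\Big|A^{-d}\sum_w\E_x\,u(w,x)\prod_{j=1}^mf_j(x+P_j(w))\Big|^{2^s}\ll[u]_s .
\]
\end{lemma}

\begin{proof}
Let $n_2$ be the number of distinct nonzero quadratic parts of the $P_j$. Let $n_1$ be the number of distinct nonzero linear parts among the $P_j$ with no quadratic part. We induct on $(n_2,n_1)$ in lexicographic order, for all $m$ at once.

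Apply Cauchy--Schwarz in $x$ to remove the factors with constant $P_j$, and call the two copies of the other variable $w$ and $w+h$. For fixed $h$, the polynomials $P_j(w)$ and $P_j(w+h)$ that remain are nonconstant and have the same pair $(n_2,n_1)$. Let $P$ be one of least degree, and replace $x$ by $x-P(w)$. If $P$ is linear, this lowers $n_1$ and preserves $n_2$. Otherwise it lowers $n_2$. There are now at most $2m$ functions, and the weight is
\[
u_h(w,x)=u(w,x-P(w))\,\overline{u(w+h,x-P(w))}.
\]
Since $A^{-d}\sum_h[u_h]_{s-1}\leq[u]_s$, the induction hypothesis and H\"older's inequality give the claim. When $n_2=n_1=0$, the same step with $P=0$ removes every $f_j$, and it can be repeated any number of times.
\end{proof}

If $u(w,x)=g(w)$, then $[u]_s\ll\|g\|_{U^{s+1}}^{2^s}$ by Cauchy--Schwarz. Hence, for $D$ of length $m$, for an integer polynomial $P$ of degree at most $2$, and for $s$ large in terms of $m$,
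\begin{equation}\label{eq:anti}
\sum_{z\in\Z^d}g(z)D(P(z))\ll A^d\|g\|_{U^s}.
\end{equation}

\subsection{Sums of periodic functions}

A function is \emph{primitive modulo $q$} if it is a linear combination of the phases $e(\ell n/q)$ with $(\ell,q)=1$. Every periodic function is uniquely a sum of primitive components.

\begin{lemma}\label{lem:periodic}
For $i\in[t]$ let $f_i=\sum_{q\leq Z}f_{i,q}$, where $f_{i,q}$ is primitive modulo $q$, vanishes if $1<q\leq Q$, and satisfies $\|f_{i,q}\|_2\leq Kq^{-1/2+1/(8t)}$. Let $\psi_1,\dots,\psi_t$ be affine-linear forms on $\Z^d$. Suppose that their linear parts are nonzero and pairwise independent modulo each prime dividing a modulus that occurs. Then for convex $\mathcal K\subset[-N,N]^d$,
\[
\sum_{\ve x\in\mathcal K\cap\Z^d}\Big(\prod_if_i(\psi_i(\ve x))-\prod_if_{i,1}\Big)\ll K^tN^d\big(Q^{-1/4}+Z^{3t}/N\big).
\]
\end{lemma}

\begin{proof}
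Fix $q_1,\dots,q_t$ with least common multiple $L$. We claim that
\begin{equation}\label{eq:MV}
\Big|\E_{\ve x}\prod_if_{i,q_i}(\psi_i(\ve x))\Big|\leq L^{-3/2}\prod_iq_i^{1/2}\|f_{i,q_i}\|_2\leq K^tL^{-11/8}.
\end{equation}
Let $p\mid L$, and order the indices so that the exponents of $p$ in the $q_i$ satisfy $e_1\geq e_2\geq\cdots$, with $e_i=0$ for $i>t$. Suppose that $e_3<e_1$. Choose $\ve v$ on which, modulo $p$, the linear part of $\psi_2$ vanishes and that of $\psi_1$ does not. Averaging over translations by multiples of $(L/p)\ve v$ annihilates the first factor and fixes the others, so the mean is zero.

We may therefore assume that $e_1=e_2=e_3$ for every $p$. For functions $h_i\geq0$ on $\Z/p^{e_i}\Z$, Cauchy--Schwarz and the independence of $\psi_1,\psi_2$ give
\[
\E\prod_ih_i(\psi_i)\leq\|h_1\|_2\|h_2\|_2\|h_3\|_2\prod_{i\geq4}\|h_i\|_\infty\leq p^{-3e_1/2}\prod_ip^{e_i/2}\|h_i\|_2 .
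\]
By the Chinese remainder theorem we may apply this one prime at a time, replacing each function by its $L^2$ norm in that coordinate. This proves \eqref{eq:MV}. The sum of \eqref{eq:MV} over tuples with $L>Q$ is $O(K^tQ^{-1/4})$. Replacing the sum over $\mathcal K$ by the mean costs $O(K^tL^{9/8}N^{d-1})$ for each tuple, and $\prod_i q_i^{1/(8t)}\leq Z^{1/8}$ improves this to $O(K^tZ^{t+1}N^{d-1})$. There are at most $Z^t$ tuples.
\end{proof}

\subsection{Sieve and Diophantine results}

Let $\kappa>0$ be a small absolute constant. For large $T$ put
\[
\W=\W(T)=\{w\in\Z[i]:|w|^2\sim T,\ \text{every prime factor of $|w|^2$ exceeds }T^\kappa\}.
\]
This set is closed under conjugation. A given prime $p$ divides $|w|^2$ for $O(T/p)$ of its elements.

\begin{lemma}\label{lem:sieve}
Let $T^{-1/20}\leq\beta\leq1$.
\begin{enumerate}
\item Let $q\leq T^{1/20}$, let $u\in\Z[i]$ be coprime to $q$, and let $t\in\R$. There are $\gg\beta T/(q\log T)^2$ elements $w\in\W$ with $w\equiv u\pmod q$ and $|w/\bar w-e^{it}|\leq\beta$.
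\item Each odd class modulo $4$ contains $\gg\beta T/\log T$ integers in $[T,(1+\beta)T]$ with no prime factor up to $T^\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply the fundamental lemma of the sieve \cite[Chapter 6]{Opera} at level $T^{1/10}$. In (1) we sift the points of a lattice coset in a sector. A prime $p\nmid q$ removes a proportion at most $\min(2/p,1/2)$, and the remainders total $O(T^{7/10+\eps})$. In (2) they total $O(T^{1/10})$.
\end{proof}

\begin{lemma}[Vinogradov]\label{lem:Vin}
Let $L\geq2$, $N\geq L^C$ and $\beta\leq L^{-C}$. Suppose that a real polynomial $P(n)=\xi n^2+\xi'n+\xi''$ has $\|P(n)\|\leq\beta$ for at least $N/L$ integers in an interval of length $N$. Then $\|q\xi\|\leq L^C\beta/N^2$ for some positive integer $q\leq L^C$.
\end{lemma}

\begin{proof}
This is contained in \cite[Lemma 4.5]{GT12}.
\end{proof}

\section{Equidistribution in Gaussian ideals}\label{sec:ideal}

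In this section $T$ is a small power of $Y$, and $\mu_w(z)=|w|^21_{w\mid z}$, a function of mean one. Fix $s\geq3$. We call $F:\Z[i]\to\C$ \emph{structured} if it is bounded, is supported on $|z|\ll Y$, and satisfies
\[
\sum_zF(z)g(z)\ll Y^{2+\eps}\|g\|_{U^s}
\]
for all $g$ supported in any disc $|z|\ll Y$. A \emph{shift} is a polynomial $P(w)$ of degree at most $2$ in $\Re w$ and $\Im w$, with Gaussian integer coefficients, such that $P(w)\ll Y$ on $\W$.

\begin{proposition}[Correlations on ideals]\label{prop:ideal}
Let $F_1,F_2$ be structured, and let $P$ be a shift with $w\mid P(w)$ for all $w\in\W$. Then
\[
\sum_{w\in\W}\Big|\sum_z(\mu_w(z)-1)F_1(z)F_2(z+P(w))\Big|\ll Y^2T^{1-c}.
\]
\end{proposition}

Below, each variable $z_i$ or $y_i$ is averaged over its own square in $\Z[i]$, centred at $0$ and of side $\asymp Y$. A function of $w$ and of a tuple $\ve x$ of such variables is \emph{simple} if it is a product of $O(1)$ factors $f(\ve x+\ve P(w))$, where $|f|\leq1$ and $\ve P$ is a tuple of shifts.

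\subsection{Periodic functions with varying modulus}

\begin{lemma}\label{lem:base}
Let $\Phi(w;z,\ve y)$ be simple. Let $u(w;z,\ve y)$ be bounded and, as a function of $z\in\Z[i]$, periodic modulo $w$ with mean zero. Then
\[
\sum_{w\in\W}\E_{z,\ve y}\,u(w;z,\ve y)\Phi(w;z,\ve y)\ll T^{1-c}.
\]
\end{lemma}

\begin{proof}
Restrict $u$ to $w\in\W$ and to the squares. Reduce $(z,\ve y)$ modulo an integer $N\asymp Y$ which is large enough to avoid wrap-around. By Lemma \ref{lem:PET} with $A=T^{1/2}$, it suffices to show that $[u]_r\ll T^{-\kappa}$ for a fixed $r$.

Consider a cube $w_\omega=w+\omega\cdot\ve h$ in $\W$ for which $|w|^2$ is coprime to $|w_\omega|^2$ for all $\omega\neq0$. For fixed $\ve y$, the variable $z$ runs over a rectangle. The summand is a product of functions with periods $|w_\omega|^2$, and the factor with $\omega=0$ has mean zero. By the Chinese remainder theorem the product has mean zero, whatever the translations $R_\omega(w)$ are. So the average over $z$ is $O(T^{2^r}/Y)$. The other cubes number $\ll T^{r+1}\sum_{p>T^\kappa}p^{-2}\ll T^{r+1-\kappa}$.
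\end{proof}

\subsection{A hypergraph estimate}

\begin{lemma}\label{lem:hyper}
Let $\mathcal H$ be a nonempty family of proper subsets of $[s]$ which is closed under taking subsets. For $e\in\mathcal H$ let $\Phi_e(w;\ve z_e,\ve y)$ be simple, where $\ve z_e=(z_i)_{i\in e}$. For fixed $z_0\ll Y$ put
\[
\Delta(w;\ve y)=\E_{z_1,\dots,z_s}\big(\mu_w(z_0+z_1+\dots+z_s)-1\big)\prod_{e\in\mathcal H}\Phi_e .
\]
Then $\sum_{w\in\W}\E_{\ve y}|\Delta(w;\ve y)|\ll T^{1-c}$.
\end{lemma}

\begin{proof}
We induct on $|\mathcal H|$, allowing any bounded number of factors and of variables $\ve y$. If $\mathcal H=\{\emptyset\}$ then $\Delta\ll T/Y$. Otherwise let $e$ be a maximal member, let $d=|e|\geq1$, and put
\[
G(w;\ve z_e,\ve y)=\E_{z_i\,(i\notin e)}\big(\mu_w(z_0+\dots+z_s)-1\big)\prod_{e'\neq e}\Phi_{e'} .
\]
Then $G\ll1$ and $\Delta=\E_{\ve z_e}\Phi_eG$.

\emph{Step 1: the shape of $G$.} We claim that
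\begin{equation}\label{eq:shape}
G=\sum_vc_v(w)\,\E_{\ve y'}\Psi_v(w;\ve z_e,\ve y,\ve y'),\qquad\sum_v\max_w|c_v(w)|\ll1,
\end{equation}
with simple $\Psi_v$. The part of $G$ coming from $-1$ has this form already. For the other part choose $j\notin e$ and substitute
\[
z_j=wv-z_0-\sum_{1\leq i\leq s,\ i\neq j}z_i .
\]
There are $O(Y^2/T)$ values of $v$, each with weight $O(T/Y^2)$. Regard the indicator of the square for $z_j$ as one more factor. Every factor involving $z_j$ omits some $z_i$ with $i\in[s]$, and after the substitution it depends on $z_i$ only through $z_j$. We can therefore absorb $wv$ into a shift of $z_i$. In the same way we absorb the original shift of $z_j$, and cancel the effect on $z_j$ of the shifts of the other variables. This proves \eqref{eq:shape}.

\emph{Step 2: control by two box norms.} For $\omega\in\{0,1\}^e$, let $\ve z^\omega$ have coordinates $z_i$ where $\omega_i=0$ and $z_i'$ where $\omega_i=1$. Define functions of $w$ and $\ve y$ by
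\[
B=\E_{\ve z_e,\ve z_e'}\prod_\omega\mathcal C^{|\omega|}G(\ve z^\omega),\qquad
B^*=\E_{\ve z_e,\ve z_e'}\prod_{i\in e}\mu_w(z_i-z_i')\prod_\omega\mathcal C^{|\omega|}G(\ve z^\omega).
\]
Thus $B$ is the $2^d$th power of the box norm of $G$. Also $B^*$ is comparable to the average of the same nonnegative quantity over products of residue classes modulo $w$.

We have $|\Delta|^2\leq\E_{\ve z_e}\overline GG$, which is the expression $\Delta$ with $\Phi_e$ replaced by $\overline G$. No other $\Phi_{e'}$ involves all of $\ve z_e$. So the term coming from $-1$ is at most $B^{1/2^d}$, by the Gowers--Cauchy--Schwarz inequality. In the term with $\mu_w$, fix the $z_i$ with $i\notin e$ and the residues modulo $w$ of the others. This fixes $\mu_w$, and the same inequality applies on the product of classes. The average of $\mu_w$ over $z_j$ is $O(1)$, so H\"older's inequality bounds this term by $O((B^*)^{1/2^d})$. Hence
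\begin{equation}\label{eq:box}
|\Delta|^{2^{d+1}}\ll B+B^*.
\end{equation}

\emph{Step 3: the two box norms agree on average.} By telescoping, $B^*-B$ is a sum of $d$ averages, whose weights are $(\mu_w(z_i-z_i')-1)\prod_{l<i}\mu_w(z_l-z_l')$ with $i,l\in e$. For $l<i$ substitute $z_l'=z_l+wv_l$, as in Step 1. The product over $\omega$ has the form $H(z_i)\overline{H(z_i')}$, where $H$ also depends on the other variables. The function
\[
u(z_i)=\E_{z_i'}\big(\mu_w(z_i-z_i')-1\big)\overline{H(z_i')}
\]
is bounded, periodic modulo $w$, and of mean zero. Expand $H(z_i)$ by \eqref{eq:shape} and apply Lemma \ref{lem:base}, absorbing the normalized coefficients into $u$. This gives
\[
\sum_{w\in\W}\E_{\ve y}(B^*-B)\ll T^{1-c}.
\]

\emph{Step 4: induction.} In $B$, insert the definition of $G$ in the factor with $\omega=0$, and use \eqref{eq:shape} in the others. Each of the latter involves only a proper subset of the variables $\ve z_e$. Adjoining $\ve z_e'$ and the copies of $\ve y'$ to $\ve y$, we bound $B$ by a weighted average of quantities $|\Delta|$ for the family $\mathcal H\setminus\{e\}$. Hence $\sum_w\E_{\ve y}B\ll T^{1-c}$. Step 3, \eqref{eq:box} and H\"older's inequality complete the induction.
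\end{proof}

\subsection{Proof of Proposition \ref{prop:ideal}}

For coefficients $|\epsilon_w|\leq1$ consider the bilinear form
\[
\Lambda(F_1,F_2)=\frac1{TY^2}\sum_{w\in\W}\epsilon_w\sum_{z\neq0,\,-P(w)}(\mu_w(z)-1)F_1(z)F_2(z+P(w)).
\]
The two omitted points are negligible. We have $\Lambda(F_1,F_2)=Y^{-2}\sum_zF_1(z)g_1(z)$, where $g_1$ is supported on $|z|\ll Y$ and is $O(Y^\eps)$ by the divisor bound. As $F_1$ is structured,
\[
|\Lambda(F_1,F_2)|^{2^s}\ll Y^\eps\|g_1\|_{U^s}^{2^s}=Y^\eps\Lambda(\mathcal D_sg_1,F_2).
\]
Since $\mu_w(z)=\mu_w(z+P(w))$, the same argument applies to the second function. It therefore suffices to show that $\Lambda(\mathcal D_sg_1,\mathcal D_sg_2)\ll T^{-c}$ for bounded $g_1,g_2$ supported on $|z|\ll Y$.

Restore the omitted points and write $z=z_0+z_1+\dots+z_s$, summing over $z_0\ll Y$ and averaging over the other $z_i$. The substitution $h_i=y_i-z_i$ shows that $\mathcal D_sg_2(z+P(w))$ is a constant $O(1)$ times
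\[
\E_{\ve y}\prod_{\omega\neq0}\mathcal C^{|\omega|}g_2\Big(z_0+P(w)+\sum_{\omega_i=0}z_i+\sum_{\omega_i=1}y_i\Big).
\]
Each factor omits some $z_i$, and $P(w)$ is a shift of the corresponding $y_i$. Treat $\mathcal D_sg_1(z)$ likewise, with new variables. Lemma \ref{lem:hyper} now gives the required bound. \qed

\section{Correlation sequences along shifted squares}\label{sec:squares}

Fix $0<\eta\leq1/4$ and put $I_0=[(1+\eta)Y^2,Y^2/\eta]$. For rational $\alpha$, let $\sigma^\alpha(n)=2a\,e(\alpha a)$ if $n=a^2$ with $a>0$, and let $\sigma^\alpha(n)=0$ otherwise. Its model is
\[
\sigma_Q^\alpha(n)=\sum_{\gamma\in\mathcal F_Q}g_\alpha(\gamma)e(-\gamma n),\qquad g_\alpha(\gamma)=\E_a\,e(\alpha a+\gamma a^2).
\]
If $\gamma$ has denominator $q$, then $g_\alpha(\gamma)=0$ unless $q\alpha\in\Z$, and always $|g_\alpha(\gamma)|^2\leq2/q$.

\begin{proposition}[Equidistribution along shifted squares]\label{prop:squares}
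Let $D$ be a correlation sequence of length $m$, let $Q$ be a small power of $Y$, let $\alpha$ have denominator at most $Q^c$, and let $I\subset I_0$ be an interval. Then
\[
\frac1Y\sum_{|b|\leq Y}\Big|\frac1{Y^2}\sum_{n\in I}D(n)(\sigma^\alpha-\sigma^\alpha_Q)(n-b^2)\Big|^2\ll Q^{-c}.
\]
\end{proposition}

Choose a smooth $\phi$ which equals $1$ on $[-1,1]$ and is supported where $y^2\leq1+\eta/2$. Choose $\psi\in C_c^\infty(0,\infty)$ with $\psi(x)=2x$ when $x>0$ and $\eta/2\leq x^2\leq1/\eta$. Define
\[
\rho(n)=\frac1Y\sum_b\phi(b/Y)e(\theta b)\sigma^\alpha(n-b^2),\qquad S(\theta)=\frac1{Y^2}\sum_{n\in I}D(n)\rho(n),
\]
and define $\rho_Q$ and $S_Q$ in the same way from $\sigma_Q^\alpha$. By Parseval's identity it suffices to prove
\begin{equation}\label{eq:goal}
Y\int_0^1|S(\theta)-S_Q(\theta)|^2\,d\theta\ll Q^{-c}.
\end{equation}
With $F(z)=1_I(|z|^2)D(|z|^2)$ we have
\begin{equation}\label{eq:S}
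S(\theta)=\frac1{Y^2}\sum_{a,b}\psi(a/Y)\phi(b/Y)e(\alpha a+\theta b)F(a+ib).
\end{equation}
The Fourier transform of $1_I$ has $L^1$ norm $O(\log Y)$, so $F$ is structured by \eqref{eq:anti}. By Fourier inversion, a fixed smooth bump at scale $Y$ is structured too. Multiplication by such a bump, or by a linear phase, preserves the property.

Let $d$ be the denominator of $\alpha$. Let $\M(H)$ be the set of $\theta\in\R/\Z$ within $H/Y$ of $\mathcal F_H$.

\subsection{Minor arcs}

\begin{lemma}\label{lem:minor}
Let $L\geq d^2$ be a small power of $Y$, and let $H=L^C$ with $C$ large. Then
\[
Y\int_{\theta\notin\M(2H)}|S(\theta)|^2\,d\theta\ll L^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $T$ be a large fixed power of $H$. For $\xi=\xi_1+i\xi_2\in\C/\Z[i]$ put $\widehat F(\xi)=\sum_zF(z)e(\Re\bar\xi z)$. The measure $d\varrho=Y^{-2}|\widehat F|^2d\xi$ has mass $O(1)$, and
\[
K(h):=Y^{-2}\sum_zF(z+h)\overline{F(z)}=\int e(-\Re\bar\xi h)\,d\varrho(\xi).
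\]
Since $F$ is radial,
\[
\sum_\zeta F(w\zeta+|w|^2h)\overline{F(w\zeta)}=\sum_\zeta F(\bar w\zeta+\bar w^2h)\overline{F(\bar w\zeta)}.
\]
Proposition \ref{prop:ideal} applies to both sides, with moduli $w$ and $\bar w$. It gives
\[
\sum_{w\in\W}|K(|w|^2h)-K(\bar w^2h)|\ll T^{1-c}
\]
for $h\ll Y/T$. For larger $h$ both terms vanish. So for any continuous $\Theta$ on $\C/\Z[i]$,
\begin{equation}\label{eq:spectral}
\sum_{w\in\W}\int\big(\Theta(|w|^2\xi)-\Theta(w^2\xi)\big)\,d\varrho(\xi)\ll\|\widehat\Theta\|_{\ell^1}T^{1-c}.
\end{equation}

Take $\Theta(\xi)=\Theta_1(d\xi_1)(1-\Theta_2(\xi_2))$. Here $\Theta_1$ is the trapezoid which is $1$ within $2TL/Y$ of $0$ and vanishes at twice that distance. Similarly $\Theta_2$ is the sum of the disjoint trapezoids which are $1$ within $TH/(2Y)$ of the points of $\mathcal F_H$ and vanish at twice that distance. Then $0\leq\Theta\leq1$ and $\|\widehat\Theta\|_{\ell^1}\ll H^2$. Put
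\[
\mathcal R=\{\xi:\|d\xi_1\|\leq L/Y,\ \xi_2\notin\M(H)\}.
\]

Let $\xi\in\mathcal R$. If $\Theta(|w|^2\xi)\neq1$, then $\xi_2$ is within $H/Y$ of a fraction $\ell/(q|w|^2)$ with $q\leq H$. At most one element of $\mathcal F_{2TH}$ is this close to $\xi_2$, so the reduced denominator $q'$ does not depend on $w$. As $q'>H\geq q$, it shares a prime with $|w|^2$. Since $q'$ has $O(1)$ prime factors above $T^\kappa$, this happens for $O(T^{1-\kappa})$ values of $w$. By Lemma \ref{lem:sieve},
\[
\sum_{w\in\W}\Theta(|w|^2\xi)\gg T/(\log T)^2\qquad(\xi\in\mathcal R).
\]

On the other hand, $\sum_{w\in\W}\Theta(w^2\xi)\leq T/L$ for every $\xi$. Otherwise $\|d\Re(w^2\xi)\|\leq4TL/Y$ for more than $T/L$ values of $w$. Then $\gg T^{1/2}/L$ of them lie on one line of direction $1$, and as many lie on one line of direction $1+i$. On these lines $d\Re(w^2\xi)$ has leading coefficients $d\xi_1$ and $-2d\xi_2$. Lemma \ref{lem:Vin} gives $q\leq L^{O(1)}$ with $\|q\xi_1\|,\|q\xi_2\|\leq L^{O(1)}/Y$. If $C$ is large, it follows that $\Theta_2(\Im(w^2\xi))=1$ for all $w\in\W$, a contradiction.

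Now \eqref{eq:spectral} yields $\varrho(\mathcal R)\ll L^{-1/2}$. By Fourier inversion in \eqref{eq:S},
\[
S(\theta)=Y^{-2}\iint\widehat\psi(x)\widehat\phi(y)\widehat F\big(\alpha+x/Y+i(\theta+y/Y)\big)\,dx\,dy .
\]
The range $\max(|x|,|y|)>L^{1/2}$ contributes $O(1/Y)$. In the remaining range the argument of $\widehat F$ lies in $\mathcal R$ whenever $\theta\notin\M(2H)$. By Cauchy--Schwarz, the quantity in the lemma is $\ll\varrho(\mathcal R)+1/Y$.
\end{proof}

\begin{lemma}\label{lem:minor-model}
If $H\leq Q$ are small powers of $Y$, then $Y\int_{\theta\notin\M(2H)}|S_Q(\theta)|^2d\theta\ll H^{-1/3}$.
\end{lemma}

\begin{proof}
Put $\widehat D(\gamma)=Y^{-2}\sum_{n\in I}D(n)e(-\gamma n)$ and $D_q=\sum_{(\ell,q)=1}|\widehat D(\ell/q)|^2$. The large sieve gives $\sum_{q\leq Q}D_q\ll1$. We have $S_Q(\theta)=Y^{-1}\sum_b\phi(b/Y)e(\theta b)\Phi(b)$, where
\[
\Phi=\sum_{q\leq Q}\Phi_q,\qquad\Phi_q(b)=\sum_{(\ell,q)=1}g_\alpha(\ell/q)\widehat D(\ell/q)e(\ell b^2/q).
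\]
A residue modulo $q$ has $O(q^\eps t_q)$ square roots, where $t_q^2$ is the largest square dividing $q$. Hence $\|\Phi_q\|_2^2\ll Y^\eps t_qD_q/q$. For $v\leq Q$,
\[
\sum_{\substack{q\leq Q\\ v\mid q}}\frac{t_q}q\ll\frac{\log Q}v\sum_{t\leq Q}\frac{(v,t^2)}t\ll\frac{(\log Q)^2}v\sum_{f\mid v}f^{1/2}\ll Y^\eps v^{-1/2}.
\]
By Cauchy--Schwarz, the primitive component of $\Phi$ modulo $v$ therefore has mean square $\ll Y^\eps v^{-1/2}\sum_{v\mid q}D_q$. The sum over $v>H$ is $O(H^{-1/3})$.

By Poisson summation, a frequency $\gamma$ of $\Phi$ contributes to $S_Q(\theta)$ its coefficient times $O_A((1+Y\|\theta+\gamma\|)^{-A})$. The frequencies are $Q^{-2}$-separated, and those in $\mathcal F_H$ are negligible outside $\M(2H)$. The lemma follows.
\end{proof}

\subsection{Sums of two squares}

Put
\[
r^\sharp(n)=4\sum_{v\leq T,\ v\mid n}\big(\chi(v)+\chi(n/v)\big).
\]

\begin{lemma}\label{lem:r}
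If $T$ is a small power of $Y$, then $\sum_{n\in I}D(n)(r-r^\sharp)(n)\ll Y^2T^{-c}$.
\end{lemma}

\begin{proof}
Write $D_I=1_ID$. Since $r=4(1*\chi)$, it suffices to show, for $A,B\geq T$, that
\[
\Sigma(A,B):=\sum_{x\sim A}\sum_{y\sim B}\chi(x)D_I(xy)\ll ABT^{-c}.
\]
Let $E=T^{c_1}$ and $\beta=E^{-c_1}$, with $c_1$ small in terms of $m$. Let $\mathcal E_\pm$ be the set of $v\in[E,(1+\beta)E]$ with $\chi(v)=\pm1$ and no prime factor up to $E^\kappa$. Put $u_\pm(n)=\E_{v\in\mathcal E_\pm}v1_{v\mid n}$.

The primitive component of $u_\pm$ modulo $q$ is the Ramanujan sum multiplied by the proportion of $v$ divisible by $q$. It is $1$ for $q=1$ and vanishes for $1<q\leq E^\kappa$. By Lemma \ref{lem:sieve} its norm is $\ll\beta^{-1}q^{-1/2}\log E$. The forms $x+\omega\cdot\ve h$ are pairwise independent modulo every prime, so Lemma \ref{lem:periodic} shows that $u_\pm-1$ has $U^s$ norm $O(\beta)$ on any interval, at any scale at least $T$. By \eqref{eq:anti} we may thus insert or delete the weight $u_\pm$ in either variable at such a scale, at a cost $O(\beta AB)$. Inserting it in $x$ gives
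\[
\Sigma(A,B)=\pm\E_{v\in\mathcal E_\pm}\,v\sum_{x':\,vx'\sim A}\ \sum_{y\sim B}\chi(x')D_I(x'vy)+O(\beta AB).
\]
Changing the ranges to $x'\sim A/E$ and $vy\sim EB$ costs $O(\beta AB)$. The variable $y'=vy$ then carries the weight $u_\pm(y')$, which we delete. Hence
\[
\Sigma(A,B)=\pm\Sigma(A/E,EB)+O(\beta AB)
\]
for both signs. Adding the two relations proves the lemma.
\end{proof}

\subsection{Major arcs}

\begin{lemma}\label{lem:major}
If $d\leq H\leq Q$ and $\theta\in\M(2H)$, then $S(\theta)-S_Q(\theta)\ll H^2Q^{-c}$.
\end{lemma}

\begin{proof}
We may assume that $m\geq2$. Let $T$ be a large fixed power of $Q$. Write $\theta=\ell/q+\theta'/Y$ with $q,|\theta'|\leq2H$, and put $q_0=2dq\leq4H^2$. The weight in \eqref{eq:S} is $\omega_0(z)\omega_1(z/Y)$, where
\[
\omega_0(a+ib)=e(\alpha a+\ell b/q),\qquad\omega_1(x+iy)=\psi(x)\phi(y)e(\theta'y).
\]

\emph{Step 1: rotating the weight.} Let $u$ be a unit of $\Z[i]$ modulo $q_0$, let $v\equiv u/\bar u\pmod{q_0}$, and let $t\in\R$. Both
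\[
F_0(z)=\omega_0(z)\omega_1(z/Y)F(z)\quad\text{and}\quad F_1(z)=\omega_0(vz)\omega_1(e^{it}z/Y)F(z)
\]
are structured. Apply Proposition \ref{prop:ideal} to each, with $P=0$ and a smooth cutoff as second function. For some $0<c_1<1/20$ and all but $O(T^{1-3c_1})$ elements $w\in\W$, we get
\[
\sum_zF_0(z)=|w|^2\sum_\zeta F_0(w\zeta)+O(Y^2T^{-c_1}),\qquad
\sum_zF_1(z)=|w|^2\sum_\zeta F_1(\bar w\zeta)+O(Y^2T^{-c_1}).
\]
By Lemma \ref{lem:sieve}, one such $w$ has $w\equiv u\pmod{q_0}$ and $|w/\bar w-e^{it}|\leq T^{-c_1}$. For this $w$ we have $F_0(w\zeta)=F_1(\bar w\zeta)+O(HT^{-c_1})$. So the sums of $F_0$ and $F_1$ differ by $O(Y^2Q^{-3})$.

Now average over $t$ and $u$. Since $\psi(x)=2x$ on the relevant range, the mean of $\omega_1(e^{it}z/Y)$ over $t$ is the same for all $z$ with $|z|^2\in I_0$. It equals $J=\pi^{-1}\int\phi(y)e(\theta'y)\,dy\ll1$. Using also $F(iz)=F(z)$, we obtain
\begin{equation}\label{eq:rotated}
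S(\theta)=JY^{-2}\sum_z\omega^*(z)F(z)+O(Q^{-3}),\qquad\omega^*(z)=\E_{j,u}\,\omega_0\big(i^j(u/\bar u)z\big).
\end{equation}

\emph{Step 2: passing to norms.} Let $z',z''$ be coprime to $q_0$, with $|z'|^2\equiv|z''|^2\pmod{4q_0}$. In $\prod_{p\mid q_0}(\Z_p\otimes\Z[i])$, the norm of $z''/z'$ is the square of some $x\in\prod_{p\mid q_0}\Z_p$ with $x\equiv1\pmod{q_0}$. So $z''/(xz')$ has norm one. By Hilbert's Theorem 90 it has the form $i^ju/\bar u$ with $u$ a unit, where $i=(1+i)/(1-i)$ accounts for the ramified prime. Hence $\omega^*(gz')=\omega^*(gz'')$ for every $g\in\Z[i]$.

Factor $z=gz'$, where $(z',q_0)=1$ and $g$ is a fixed generator of an ideal of norm $n_0\mid q_0^\infty$. Averaging over the ideals of each norm, we find that
\[
\sum_{|z|^2=n}\omega^*(z)=r(n)\sum_{n_0\mid q_0^\infty}h_{n_0}(n),
\]
where $|h_{n_0}|\leq1$, and $h_{n_0}$ has period $4q_0n_0$ and is supported on multiples of $n_0$. As $\sum_{n_0\mid q_0^\infty}n_0^{-1/2}\ll Y^\eps$, the terms with $n_0>Q^8$ contribute $O(Q^{-3})$ to \eqref{eq:rotated}. In the others, expand $h_{n_0}$ into linear phases and apply Lemma \ref{lem:r}. This gives
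\begin{equation}\label{eq:M}
\sum_{n\in I}D(n)\big(\rho(n)-M(n)\big)\ll Y^2Q^{-3},\qquad M=Jr^\sharp\sum_{n_0\leq Q^8}h_{n_0}.
\end{equation}
The function $M$ does not depend on $D$ or $I$.

\emph{Step 3: identifying the model.} For each $f\leq Q^8T$, the function $M$ has $O(Y^\eps)$ terms which are bounded, supported on multiples of $f$, and of period $4q_0f$. It has no other terms. Its Fourier coefficient at a fraction of denominator $q'$ is therefore
\[
\ll Y^\eps\sum_{f\leq Q^8T,\ q'\mid4q_0f}\frac1f\ll\frac{Y^\eps q_0}{q'},
\]
and its primitive component modulo $q'$ has norm $\ll Y^\eps q_0q'^{-1/2}$. By Lemma \ref{lem:periodic} and \eqref{eq:anti}, the components with $q'>Q$ contribute $O(Y^2H^2Q^{-c})$ to $\sum_{n\in I}D(n)M(n)$.

For $\gamma\in\mathcal F_Q$, apply \eqref{eq:M} with $I=I_0$ and $D(n)=e(\gamma n)$. Splitting $a$ into residue classes shows that the mean of $\rho(n)e(\gamma n)$ on $I_0$ is
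\[
g_\alpha(\gamma)Y^{-1}\sum_b\phi(b/Y)e(\theta b+\gamma b^2)+O(Q^2/Y).
\]
The main term is the coefficient of $e(-\gamma n)$ in $\rho_Q$. So the corresponding coefficient of $M$ differs from it by $O(Q^{-3})$. The components of $M$ with $q'\leq Q$ thus add up to $\rho_Q+O(1/Q)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:squares}]
Take $L=Q^{c_2}$ and $H=L^C$ as in Lemma \ref{lem:minor}, and suppose that $d\leq L^{1/2}$. The set $\M(2H)$ has measure $O(H^3/Y)$. By Lemmas \ref{lem:minor}, \ref{lem:minor-model} and \ref{lem:major}, the left side of \eqref{eq:goal} is $\ll L^{-1/2}+H^{-1/3}+H^7Q^{-c}$. It remains to choose $c_2$ small in terms of $m$.
\end{proof}

\section{A pseudorandom majorant}\label{sec:majorant}

Put $t=k2^{k-1}$. Following \cite[Definition 2.2]{CFZ}, a function $\nu:\Z/N\Z\to[0,\infty)$ satisfies the \emph{$k$-linear forms condition} if $\E\prod_\psi\nu(\psi)=1+o(1)$ for every subfamily of the $t$ forms
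\[
\sum_{i\neq j}(i-j)x_i^{(\omega_i)}\qquad\big(j\in[k],\ \omega\in\{0,1\}^{[k]\setminus\{j\}}\big)
\]
in $2k$ variables. These forms are pairwise independent modulo every large prime.

We use the enveloping sieve of \cite{RR,GT06}, with weights that depend on $b$. Let $R=Y^{\delta_1}$ and $W\leq R$. Let $\rho_b(p)\leq2$ be the number of roots of $a^2+b^2$ modulo $p$. For $p\nmid W$ put $h(p)=\rho_b(p)/(p-\rho_b(p))$. Let $\Psi_p(a)=-1$ if $p\mid a^2+b^2$, and $\Psi_p(a)=h(p)$ otherwise. Extend $h$ and $\Psi$ multiplicatively and, summing over squarefree $v$ coprime to $W$, define
\[
G_b=\sum_{v\leq R}h(v),\qquad\beta_b(a)=\frac1{G_b}\Big(\sum_{v\leq R}\Psi_v(a)\Big)^2 .
\]
We have $\E\Psi_p=0$, $\E\Psi_p^2=h(p)\leq4/p$ and $\E|\Psi_p|\leq4/p$. So $\beta_b$ has mean $1$ and period coprime to $W$, and $\beta_b(a)=G_b$ when $a^2+b^2$ is a prime above $R$.

The product $\Psi_v\Psi_{v'}$ contributes to a frequency of denominator $q$ only if $v=v_0f$ and $v'=v_0f'$ with $[f,f']=q$. The contribution is then at most $h(v_0)\prod_{p\mid q}(4/p)$. Hence the Fourier coefficients of $\beta_b$ satisfy
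\begin{equation}\label{eq:beta}
|\widehat\beta_b(\ell/q)|\leq12^{\omega(q)}/q\qquad((\ell,q)=1),
\end{equation}
where $\omega(q)$ is the number of prime factors. For $b\leq Y$, the standard lower bound in Selberg's sieve \cite[Lemma 4.1]{HR} and Mertens' theorem give
\begin{equation}\label{eq:G}
G_b\gg\frac{\log Y}{\Sg(b)}\prod_{p\mid W}\Big(1-\frac{\rho_b(p)}p\Big).
\end{equation}

Call an integer $a_0$ \emph{good} if $g=(2a_0,W)$ satisfies $g^3\mid W$, and then put $V=W/g$. In this case
\begin{equation}\label{eq:perm}
\frac{(a_0+Vx)^2-a_0^2}W=\frac{2a_0}gx+\frac W{g^2}x^2 .
\end{equation}
Each prime $p\mid W$ divides $W/g^2$ but not $2a_0/g$. So this polynomial permutes the residues modulo every power of $p$. Also $(2a,W)=g$ for all $a\equiv a_0\pmod V$, so these classes partition the good integers.

\begin{proposition}[The linear forms condition]\label{prop:majorant}
For some $\delta_1=\delta_1(k)>0$ the following holds. Let $W\leq Y^{\delta_1}$ be divisible by all primes up to $w_0$, where $w_0\to\infty$ with $Y$. Let $\B\subset[1,Y]$ lie in one class $b_0\bmod W$, with $|\B|\geq Y^{1-\delta_1}$ and
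\begin{equation}\label{eq:regular}
\max_r|\B\cap(r+q\Z)|\leq q^{-1+1/(20t)}|\B|\qquad\big(q\leq Y^{1/10},\ (q,W)=1\big).
\end{equation}
Let $a_0$ be good, let $n_1\equiv a_0^2+b_0^2\pmod W$, and let $N\asymp Y^2/W$ be a prime with $n_1+W[N]\subset I_0$. Identify $\Z/N\Z$ with $[N]$. Then
\[
\nu(n)=\frac V{W|\B|}\sum_{b\in\B}\ \sum_{\substack{a>0,\ a\equiv a_0\ (V)\\ a^2+b^2=n_1+Wn}}2a\,\beta_b(a)
\]
satisfies the $k$-linear forms condition, and $\|\nu\|_\infty^k=o(N)$.
\end{proposition}

\begin{proof}
Write $V1_{a\equiv a_0\,(V)}\beta_b(a)=\sum_\alpha c_b(\alpha)e(\alpha a)$. Here $|c_b(\alpha)|\leq1$ and the denominators are at most $Y^{3\delta_1}$. Then
\[
\nu(n)=W^{-1}\E_{b\in\B}\sum_\alpha c_b(\alpha)\sigma^\alpha(n_1+Wn-b^2).
\]
Define $\nu_Q$ by replacing $\sigma^\alpha$ with $\sigma_Q^\alpha$. We have $\nu\ll Y^{8\delta_1}$, which gives the last assertion, and $\nu_Q\ll Y^{8\delta_1}Q^2$.

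\emph{Step 1: replacing $\nu$ by its models.} Let $D$ be as in \eqref{eq:dual}. Since $W$ is invertible modulo $N$, the function $1_{n\equiv n_1\,(W)}D((n-n_1)/W)$ is a correlation sequence of length at most $t+2$. Proposition \ref{prop:squares} and Cauchy--Schwarz in $b$ give
\[
\E_{n\in[N]}(\nu-\nu_Q)(n)D(n)\ll Y^{8\delta_1}Q^{-c},
\]
provided that $Y^{3\delta_1}\leq Q^c$. Fix this value of $c\leq1$. Let $Q_t$ be a small power of $Y$, and put $Q_{j-1}=Q_j^{c/(10t)}$ for $j=t,\dots,1$. Choose $\delta_1$ so that $Y^{8\delta_1}\leq Q_0$.

In an average $\E\prod_j\nu(\psi_j)$, replace the $j$th factor by $\nu_{Q_j}(\psi_j)$, for $j=1,2,\dots$ in turn. At the $j$th step the other factors are $O(Q_{j-1}^3)$. By \eqref{eq:dual} the error is $O(Q_{j-1}^{3t}Q_j^{-c})=o(1)$.

\emph{Step 2: the components of $\nu_Q$.} From the definitions,
\[
\nu_Q(n)=\frac1W\sum_{\gamma\in\mathcal F_Q}u(W\gamma)e(-W\gamma n),\qquad
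u(\xi)=\E_{b\in\B}\,\E_{a\equiv a_0\,(V)}\,\beta_b(a)\,e\Big(\xi\,\frac{a^2+b^2-n_1}W\Big).
\]
The coefficient of $e(-\xi n)$ is thus $u(\xi)$ times a number in $[0,1]$, and it vanishes unless $\xi\in\mathcal F_Q$. For $Q\geq W$ the constant term is $u(0)=1$.

Let $\xi=\ell/q$ be reduced. If $(q,W)>1$, then $u(\xi)=0$ by \eqref{eq:perm} and the Chinese remainder theorem. If $(q,W)=1$ and $W\ell'\equiv\ell\pmod q$, then
\[
u(\ell/q)=\sum_{j\bmod q}g_{j/q}(\ell'/q)\,\E_{b\in\B}\,\widehat\beta_b(j/q)\,e\big(\ell'(b^2-n_1)/q\big).
\]
By \eqref{eq:beta}, $\sum_j\max_b|\widehat\beta_b(j/q)|\ll q^\eps$. Minkowski's inequality in $j$, the Gauss sum bound and orthogonality in $\ell'$ give
\[
\sum_{(\ell,q)=1}|u(\ell/q)|^2\ll q^\eps\,\E_{b,b'\in\B}1_{b^2\equiv b'^2\,(q)}\ll q^{-1+1/(4t)}.
\]
The last step uses \eqref{eq:regular} and the fact that $b^2\equiv b'^2$ has $O(q^{1+\eps})$ solutions modulo $q$.

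\emph{Step 3: conclusion.} Split $[N]^{2k}$ into $O(1)$ convex sets, on each of which the representative in $[N]$ of every $\psi_j$ is an affine-linear form. The moduli occurring in $\nu_{Q_j}$ have no prime factor up to $w_0$. Lemma \ref{lem:periodic} therefore gives
\[
\E\prod_j\nu_{Q_j}(\psi_j)=1+O\big(w_0^{-1/4}+Q_t^{3t}/N\big)=1+o(1).\qedhere
\]
\end{proof}

\section{Gowers uniformity and arithmetic progressions}\label{sec:deduction}

\subsection{Proof of Theorem \ref{thm:U}}

Embed $(2Y^2,4Y^2]$ in $\mathbb F_N$, for a prime $N\asymp Y^2$ large enough to avoid wrap-around, and expand the $2^s$th power of the norm. Take small powers $Q<Q_1<\dots<Q_{2^s}$ of $Y$, each a large power of the previous one. We have $r_\lambda\ll Y^\eps$ and $r_{\lambda,Q_j}\ll Q_j^2$. As in Step 1 above, Proposition \ref{prop:squares} lets us replace $r_\lambda$ by $r_{\lambda,Q_j}$ at the $j$th vertex, with total error $O(1/Q)$.

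The function $r_{\lambda,Q_j}-r_{\lambda,Q}$ has primitive components only to moduli $q>Q$. Their mean squares are
\[
\ll Y^{-2}\#\{b,b'\leq Y:b^2\equiv b'^2\ (\mathrm{mod}\ q)\}\ll q^{-1+\eps}.
\]
Lemma \ref{lem:periodic} bounds the remaining average by $O(Q^{-1/4})$. \qed

\subsection{Proof of Theorem \ref{thm:Sz}}

Put $\kappa_1=1/(60t)$ and $\delta=\kappa_1\delta_1/10$.

\emph{Step 1: selecting values of $b$.} For $Y^{1/2}\leq x\leq Y$, the upper bound sieve shows that $a^2+b^2$ is prime for $O(\Sg(b)x/\log Y)$ values $a\leq x$. Also $\Sg(b)=Y^{o(1)}$. So for a small $\eps_0=\eps_0(c_0)$, at least $Y^{1-2\delta}$ elements $b\in\B$ have $a^2+b^2\in\A$ for at least $\frac{c_0}4\Sg(b)Y/\log Y$ values $a\in[\eps_0Y,Y]$.

By pigeonholing, restrict $b^2$ to one interval $((j-1)\eps_0^2Y^2/4,\,j\eps_0^2Y^2/4]$. Rename the square root of its right endpoint as $Y$. From now on implied constants may depend on $c_0$. We obtain $\eta=\eta(c_0)>0$ and $\B'\subset[1,Y]$ with $|\B'|\geq Y^{1-3\delta}$, such that
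\begin{equation}\label{eq:rich}
\#\{a>0:a^2+b^2\in\A'\}\gg\frac{\Sg(b)Y}{\log Y}\quad(b\in\B'),\qquad\A'=\A\cap\Big[(1+10\eta)Y^2,\frac{Y^2}{10\eta}\Big].
\end{equation}
All these $a$ have size $\asymp Y$.

\emph{Step 2: choosing $W$.} Let $w_0=\lfloor\log\log Y\rfloor$. Among all cubes $W=U^3\leq Y^{1/2}$ with $w_0!\mid U$, and all classes $b_0\bmod W$, choose a pair that maximizes $W^{1-\kappa_1}|\B^*|$, where $\B^*=\B'\cap(b_0+W\Z)$. The choice $U=w_0!$ shows that the maximum is at least $Y^{1-4\delta}$. It is also at most $2YW^{-\kappa_1}$. Hence $W\leq Y^{\delta_1/2}$ and $|\B^*|\geq Y^{1-\delta_1}$.

Let $q\leq Y^{1/10}$ be coprime to $W$. By maximality, each class modulo $q^3$ contains at most $q^{-3+3\kappa_1}|\B^*|$ elements of $\B^*$. Summing over $q^2$ such classes gives \eqref{eq:regular} for $\B^*$.

\emph{Step 3: choosing $a_0$.} Call $a$ admissible if $(a^2+b_0^2,W)=1$, and let $\Delta$ be the density of such $a$. It equals the product in \eqref{eq:G} for every $b\in\B^*$. By \eqref{eq:rich},
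\begin{equation}\label{eq:mass}
\sum_{a>0}G_b1_{\A'}(a^2+b^2)\gg\Delta Y\qquad(b\in\B^*).
\end{equation}
Only admissible $a$ contribute. The summand is at most $\beta_b(a)$, so each class modulo $W$ contributes $O(Y/W)$.

If $a$ is not good, then $p^{e+1}\mid2a$ for some $p^e\,\|\,U$ with $e\geq1$. Here $p^{e+1}\geq\max(p^2,w_0)$. At least half the residues modulo each prime are admissible. Hence the proportion of admissible classes that are not good is $\ll\sum_p\min(p^{-2},w_0^{-1})=o(1)$, and \eqref{eq:mass} holds with $a$ restricted to good values. The good admissible integers form a disjoint union of classes $a_0\bmod V$ with $\sum1/V\leq\Delta$. For one of these classes,
\begin{equation}\label{eq:class}
\E_{b\in\B^*}\sum_{a>0,\ a\equiv a_0\,(V)}G_b1_{\A'}(a^2+b^2)\gg Y/V .
\end{equation}

\emph{Step 4: transference.} Let $n_1$ be the least integer above $(1+\eta)Y^2$ with $n_1\equiv a_0^2+b_0^2\pmod W$. Let $N$ be a prime with $Y^2/(4\eta)\leq WN\leq Y^2/(2\eta)$. Take $\nu$ from Proposition \ref{prop:majorant}, applied to $\B^*$, and put $f(n)=\nu(n)1_{\A'}(n_1+Wn)$. Then $0\leq f\leq\nu$, and $\E f\gg1$ by \eqref{eq:class}.

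The relative Szemer\'edi theorem \cite[Theorem 2.4]{CFZ} states that these two properties and the $k$-linear forms condition imply
\[
\E_{x,h\in\Z/N\Z}f(x)f(x+h)\cdots f(x+(k-1)h)\gg1 .
\]
The terms with $h=0$ contribute $o(1)$. Since $f$ is supported in $[1,2N/5]$, any other progression in its support is a progression of integers. Its image under $n\mapsto n_1+Wn$ lies in $\A$. \qed

\subsection{Proof of Theorem \ref{thm:GT}}

The supply of primes comes from Merikoski's work. We use the following consequence of the regular case of his lower bound, in which there is no exceptional zero \cite[Section 3]{Mer}. For sets that do not concentrate on the multiples of a large integer, one can use the unconditional asymptotic formula \cite[Theorem 1.3]{Mer} instead.

\begin{lemma}[Merikoski]\label{lem:Mer}
For every small $\eps_1>0$ there is $\delta>0$ such that the following holds for large $X$. Suppose that no Hecke $L$-function of a real character of $(\Z[i]/u\Z[i])^\times$ with $|u|\leq X$ has a real zero above $1-\eps_1/\log X$. If $\B\subset[X^{1/2}/4,X^{1/2}/2]\cap\Z$ and $|\B|\geq X^{1/2-\delta}$, then
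\[
\#\{(a,b):a>0,\ b\in\B,\ a^2+b^2\leq2X\text{ is prime}\}\gg_{\eps_1}\frac{X^{1/2}}{\log X}\sum_{b\in\B}\Sg(b).
\]
\end{lemma}

Exceptional zeros can be avoided by the usual choice of scale. By the Landau--Page theorem (see \cite[Section 2]{Mer}), there is a small absolute $\eps_1>0$ such that the primitive real characters with $|u|\leq Z$ have between them at most one real zero above $1-4\eps_1/\log Z$. Call $Z$ \emph{regular} if they have none above $1-2\eps_1/\log Z$. If $Z$ is not regular and $\beta$ is the zero, define $Z'>Z$ by $\beta=1-2\eps_1/\log Z'$. By uniqueness, $Z'$ is regular. So there are arbitrarily large regular $Z$.

For such $Z$, some interval $(Y_1/2,Y_1]$ with $Y_1\leq Z^{1/2}/2$ contains at least $Z^{1/2-\delta}$ elements of $\B$. Then $X=4Y_1^2$ lies in $[Z^{1/2},Z]$, so Lemma \ref{lem:Mer} applies to this part of $\B$ if $\delta$ is small. Theorem \ref{thm:Sz}, with $Y=3Y_1$, now gives a non-trivial $k$-term progression of primes $a^2+b^2$ with $b\in\B$ and $b>Y_1/2$. Letting $Z\to\infty$ proves the theorem. \qed

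\subsection{Proof of the corollary}

For (1), let $1\leq x_j,y_j\leq Y^{2^{-j}}$. We claim that $\sum_{j\geq i}x_j^{2^j}=\sum_{j\geq i}y_j^{2^j}$ has $O(Y^\eps\prod_{j\geq i}Y^{2^{-j}})$ solutions. Argue by downward induction on $i$. The solutions with $x_i=y_i$ are covered by the induction hypothesis. By the divisor bound the others number $O(Y^\eps\prod_{j>i}Y^{2^{1-j}})$, which is also acceptable. Cauchy--Schwarz now shows that $x_1^2+\dots+x_r^{2^r}$ takes $\gg Y^{1-2^{-r}-\eps}$ values up to $rY$, so Theorem \ref{thm:GT} applies.

In (3) and (4), the numbers of permitted $b\leq Y$ are $\gg Y^{\log(r-1)/\log r}$ and $Y^{1-1/r+o(1)}$ respectively, and Theorem \ref{thm:GT} applies again.

For (2), use Theorem \ref{thm:Sz} with $\B=[1,Y^{1-3/r}]\cap\Z$, and let $\A$ consist of the primes $a^2+b^2$ with $Y/2\leq a\leq Y$ and $b\in\B$. We have $\sum_{b\in\B}\Sg(b)\ll|\B|$. The prime number theorem for narrow sectors \cite{Ricci} supplies $\gg Y|\B|/\log Y$ such pairs $(a,b)$. \qed

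\end{document}
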